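# Joint ergodicity along generalized polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that sequences $\mathcal T_1(n),\dots,\mathcal T_k(n)$ of commuting measure preserving transformations, with arbitrary generalized polynomials of several variables as exponents, are jointly ergodic iff $\mathcal T_1\times\dots\times\mathcal T_k$ and all $\mathcal T_i^{-1}\mathcal T_j$, $i\ne j$, are ergodic. The proof rests on a seminorm estimate valid for all generalized polynomials and all commuting transformations, which also provides characteristic factors. The same criterion is obtained along primes and for a continuous parameter.

## 0. Introduction

Let $(X,\mathcal B,\mu)$ be a standard probability space. All transformations below are invertible and measure preserving. We write $\operatorname{Av}$ for the average over a finite set, fix a Følner sequence $(\Phi_N)$ in $\mathbb Z^d$, and put $\operatorname{C-lim}u_n=\lim_N\operatorname{Av}_{n\in\Phi_N}u_n$. Limits of functions are taken in $L^2$ norm.

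**Definition.** Sequences $\mathcal T_1(n),\dots,\mathcal T_k(n)$, $n\in\mathbb Z^d$, of transformations are *jointly ergodic* if
$$\operatorname{C-lim}\ \mathcal T_1(n)f_1\cdots\mathcal T_k(n)f_k=\prod_{i=1}^k\int f_i\,d\mu\qquad\text{for all } f_1,\dots,f_k\in L^\infty(X).$$
When $k=1$, the sequence is called *ergodic*.

The first criterion for this property is due to Berend and Bergelson:

**Theorem 0.1** ([BB]). *For commuting $T_1,\dots,T_k$, the sequences $T_1^n,\dots,T_k^n$ are jointly ergodic iff $T_1\times\dots\times T_k$ and all $T_i^{-1}T_j$, $i\neq j$, are ergodic.*

Deciding for which exponents such a criterion holds is known as the joint ergodicity classification problem ([Ku], Problem 17). Bergelson, Leibman and Son [BLS] proved the criterion for generalized linear functions. For ordinary polynomials it was conjectured in [DKS], proved for sequences $T_i^{p_i(n)}$ by Frantzikinakis and Kuca [FK1], [FK2], and proved in full by Koutsogiannis, Kuca and Sun [KKS]. It was established in [DKKST] for sequences $T_i^{[a_i(n)]}$ with $a_i$ in a large class of Hardy functions, including the real polynomials.

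*Generalized polynomials* form the smallest ring of functions $\mathbb Z^d\to\mathbb R$ that contains the real polynomials and is closed under taking the integer part $[\cdot]$. Examples are $n[\alpha n]$, $[n\{\alpha n^2\}]$ and $[\alpha n[\beta m]][\gamma m^3]$. Norm convergence of multiple averages along generalized polynomials of one variable was proved only recently, by Liu [Li], by a method that does not identify the limit. For a weakly mixing transformation, single averages are covered by [BHS], and limits along idempotent ultrafilters are studied in [BM]. To our knowledge, the value of the multiple Cesàro limit was not known even in this case.

A *GP-sequence* in a commutative group $G$ of transformations is a sequence $\mathcal T(n)=T_1^{\varphi_1(n)}\cdots T_r^{\varphi_r(n)}$, where $T_l\in G$ and the $\varphi_l$ are integer valued generalized polynomials. Our main result contains the criteria of [BB], [BLS] and the commutative criterion of [KKS], and places no restriction on the exponents.

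**Theorem 0.2.** *GP-sequences $\mathcal T_1,\dots,\mathcal T_k$ in a commutative group of transformations of $X$ are jointly ergodic iff $\mathcal T_1\times\dots\times\mathcal T_k$ is ergodic on $X^k$ and $\mathcal T_i^{-1}\mathcal T_j$ is ergodic on $X$ for all $i\ne j$.*

We also find characteristic factors in situations where joint ergodicity fails. Let $\mathcal Z_s$ be the Host–Kra factor of order $s$ of the group generated by the transformations involved (see Section 2). Say that an integer valued $\varphi$ *tends to infinity in density* if each of its level sets has density zero.

**Theorem 0.3.** *Let $\mathcal T_1,\dots,\mathcal T_k$ be GP-sequences in a commutative group. Assume that either*

(i) *all $\mathcal T_i$ and all $\mathcal T_i^{-1}\mathcal T_j$, $i\ne j$, are ergodic, or*

(ii) *$\mathcal T_i(n)=T^{\varphi_i(n)}$ for a single arbitrary $T$, and all $\varphi_i$ and $\varphi_i-\varphi_j$, $i\neq j$, tend to infinity in density.*

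*Then there is $s$, depending only on the exponents, such that $\operatorname{C-lim}\prod_i\mathcal T_i(n)f_i=0$ whenever the $f_i$ are bounded and $\mathbb E(f_i|\mathcal Z_s)=0$ for some $i$.*

Two special cases are worth recording.

**Corollary 0.4.** *Let $T$ be a weakly mixing transformation of a nontrivial space, and let $\varphi_1,\dots,\varphi_k$ be integer valued generalized polynomials. Then $T^{\varphi_1(n)},\dots,T^{\varphi_k(n)}$ are jointly ergodic iff all $\varphi_i$ and $\varphi_i-\varphi_j$, $i\ne j$, tend to infinity in density.*

**Corollary 0.5.** *Let $T_1,\dots,T_k$ commute, let $T_1^n,\dots,T_k^n$ be jointly ergodic, and let an integer valued generalized polynomial $\varphi$ tend to infinity in density. Then $T_1^{\varphi(n)},\dots,T_k^{\varphi(n)}$ are jointly ergodic iff $\operatorname{C-lim}\lambda^{\varphi(n)}=0$ for every eigenvalue $\lambda\neq1$ of $T_1\times\dots\times T_k$.*

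Along primes, [BLS] gives a sufficient condition for generalized linear exponents. We obtain a necessary and sufficient one for all generalized polynomials.

**Theorem 0.6.** *For $d=1$, Theorem 0.2 remains true if ergodicity and joint ergodicity are both defined by averaging over the primes $p\le N$.*

The hypotheses of Theorem 0.2 cannot simply be dropped. The criterion fails for ordinary polynomials in 2-step nilpotent groups [KKS], and for the exponents $n$, $n+[\log_2n]$ [DKKST]. We do not determine what should replace it for nilpotent groups.

Sections 1 and 2 are preparatory. In Section 3 we prove the seminorm estimate, Theorem 3.1, which for ordinary polynomials is due to [KKS]. We first use Bergelson's PET induction [Be] to obtain control by seminorms in unspecified directions, and then correct the directions by induction on the dimension of the acting group. The second step has the same purpose as the seminorm smoothing of [FK1]; it requires no concatenation theorem. Theorem 0.2 is proved in Section 4. Sections 5 and 6 treat primes and a continuous parameter.

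## 1. Generalized polynomials

For a bounded real function $u$ on $\mathbb Z^d$, let $M^*(u)$ be the supremum of $\limsup_N\operatorname{Av}_{n\in\Psi_N}u(n)$ over all Følner sequences $(\Psi_N)$. Put $d^*(E)=M^*(1_E)$, and call $E$ *negligible* if $d^*(E)=0$.

Throughout, $W$ is a finite dimensional Euclidean space. For $a\colon\mathbb Z^d\to W$ we write "$a\to\infty$ on $E$" if $\{n\in E:|a(n)|\le R\}$ is negligible for every $R$.

A *GP-mapping* is a mapping $\mathbb Z^d\to W$ whose coordinates are generalized polynomials. A *GP-set* is a set whose indicator is a generalized polynomial. GP-sets form an algebra. For any generalized polynomial $\varphi$, this algebra contains $\{\varphi=0\}$, whose indicator is $[1-\frac12\{\varphi\}-\frac12\{\sqrt2\varphi\}]$. Hence it contains $\{\alpha\le\varphi<\beta\}=\{[(\varphi-\alpha)/(\beta-\alpha)]=0\}$.

We rely on the following theorem of Bergelson and Leibman.

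**Theorem 1.1** ([BL], Theorem A and Corollary 0.25). *The bounded GP-mappings are exactly the mappings $n\mapsto F(g(n)z)$, where $g$ is an ergodic action of $\mathbb Z^d$ by translations on a compact nilmanifold $Z$, $z\in Z$, and $F$ is piecewise polynomial. Their averages converge along all Følner sequences to one and the same limit.*

Here each component of $Z$ is parametrized by a cube $[0,1)^m$, with Haar measure proportional to Lebesgue measure. The cube is split into finitely many sets defined by polynomial inequalities, and $F$ is a polynomial on each of them.

In particular, every GP-set has a density independent of the Følner sequence. Since ergodic actions by translations on nilmanifolds are uniquely ergodic, we also get:

**Corollary 1.2.** *For a bounded GP-mapping $b$ there are a finite partition of $\mathbb Z^d$ into GP-sets $E$ and polynomial mappings $F_E$ on $[0,1]^m$ such that $b(E)\subseteq F_E([0,1]^m)$ and, for every closed set $C$,*
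$$d^*\{n\in E:b(n)\in C\}\le\operatorname{Leb}(F_E^{-1}C).$$

Every GP-mapping can be written as
$$a(n)=P_n(n),\qquad P_n(x)=\sum_\alpha b_\alpha(n)x^\alpha,$$
where the sum is finite and the $b_\alpha$ are bounded GP-mappings. Indeed, scalar functions of this form constitute a ring, and $[\varphi]=\varphi-\{\varphi\}$. Given any such representation, put $\dot a(n)=P_n-P_n(0)$. This is a bounded GP-mapping into a finite dimensional space of polynomials.

**Lemma 1.3.** *The mapping $a$ is bounded on $\{\dot a=0\}$, and $a\to\infty$ on $\{\dot a\ne0\}$.*

**Proof.** Only the second claim needs proof, and we may assume $W=\mathbb R$. The set $S=\{\dot a\ne0,\ -R\le a<R\}$ is a GP-set. Let
$$B_\varepsilon=\{n:0<|b_\alpha(n)|\le\varepsilon\text{ for some }\alpha\}.$$
A nonzero polynomial vanishes only on a null set, so Corollary 1.2 gives $d^*(B_\varepsilon)\to0$ as $\varepsilon\to0$.

Let $D$ exceed the degrees of all $P_n$, and let $\Psi_N=\prod_{i=1}^d[N^{D^i},2N^{D^i}]$. On $\Psi_N$ the monomials $n^\alpha$ are comparable to pairwise distinct powers of $N$. Outside $B_\varepsilon$, the largest monomial with a nonzero coefficient dominates the others. Thus $S\cap\Psi_N\subseteq B_\varepsilon$ for large $N$, and $S$ has density zero. ∎

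Call $a$ *almost linear on $E$* if $a-L$ is bounded on $E$ for some linear mapping $L$. Call it *nonlinear on $E$* if for every GP-mapping $c$ there are sets $B_h$, $h\in\mathbb Z^d$, such that
$$a(n)-c(n-h)\to\infty\ \text{ on }E\setminus B_h\text{ for each }h,\qquad \lim_{R\to\infty}\operatorname{Av}_{h\in[-R,R]^d}d^*(B_h)=0.\tag{1.1}$$
Both properties pass to subsets of $E$.

**Lemma 1.4.** *For a GP-mapping $a$ there is a finite partition of $\mathbb Z^d$ into GP-sets $E$, each with the following properties.*

(i) *There is a subspace $V\subseteq W$ such that $a$ is bounded modulo $V$ on $E$, and $a\to\infty$ modulo $K$ on $E$ for every subspace $K\not\supseteq V$.*

(ii) *The mapping $a$ is almost linear or nonlinear on $E$.*

**Proof.** Apply Corollary 1.2 to $\dot a$, so that each $F_E(t)$ is a $W$-valued polynomial in $x$.

(i) Let $V$ be spanned by the coefficients of all $F_E(t)$. Then $\dot a=0$ modulo $V$ on $E$. If $K\not\supseteq V$, then $F_E$ modulo $K$ is a nonzero polynomial in $t$. Hence $\{n\in E:\dot a(n)=0\bmod K\}$ is negligible, and Lemma 1.3 applies.

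(ii) If $F_E$ is constant and its value is linear in $x$, then $a$ is almost linear on $E$. Assume otherwise. Write $c(n)=Q_n(n)$ as above, and consider the GP-sets
$$B_h=\{n\in E: P_n(x)-Q_{n-h}(x-h)\text{ does not depend on }x\}.$$
Lemma 1.3 gives the first half of (1.1). On $B_h$ we have $\nabla P_n(h)=\nabla Q_{n-h}(0)$, and the right side is bounded by a constant $c_0$ independent of $n$ and $h$.

Suppose that $F_E(t)$ has degree at least 2 in $x$ for some, and hence almost every, $t$. Then
$$d^*(B_h)\le\operatorname{Leb}\{t:|\nabla F_E(t)(h)|\le c_0\}.$$
For almost every $t$ the polynomial $h\mapsto\nabla F_E(t)(h)$ is nonconstant, so it tends to infinity on $\mathbb Z^d$ by Lemma 1.3. Dominated convergence yields (1.1).

It remains to treat the case where all $F_E(t)$ are linear in $x$ and $F_E$ is nonconstant. The level sets of $F_E$ are then null. So its range is covered by finitely many closed sets $C$ with $\operatorname{Leb}(F_E^{-1}C)<\varepsilon$. For large $R$, each set $\{n\in E:\dot a(n)\in C\}$ occupies a proportion less than $\varepsilon$ of every translate of $[-R,R]^d$.

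If $l+h\in B_h$, then $l+h\in E$ and $\dot a(l+h)=\nabla Q_l(0)$. Thus $\operatorname{Av}_{h\in[-R,R]^d}1_{B_h}(l+h)<\varepsilon$ for every $l$. Averaging over $l$, and using that the $B_h$ have densities, we get (1.1). ∎

Write $\deg_Ea\le D$ if
$$\sum_{\omega\in\{0,1\}^{D+1}}(-1)^{|\omega|}a(n+\omega_1h_1+\dots+\omega_{D+1}h_{D+1})=0$$
whenever all the arguments lie in $E$. Degree $0$ means that $a$ is constant on $E$. If $\deg_Ea\le D$ with $D\geq1$, then $a(n-h)-a(n)$ has degree at most $D-1$ on $E\cap(E+h)$. For $d=1$ the next lemma is due to Tointon [To]; it is also used in [Li].

**Lemma 1.5.** *A GP-mapping has finite degree on each cell of some finite partition of $\mathbb Z^d$ into GP-sets.*

**Proof.** The property holds for polynomials and is preserved by sums. On a cube with all vertices in $E$, a function of degree at most $D$ on $E$ is a polynomial of degree at most $D$ in $\omega$. Hence the property is preserved by products.

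If $\deg_E\varphi\le D$, split $E$ according to the interval $[j2^{-D-1},(j+1)2^{-D-1})$ containing $\{\varphi\}$. On each cell, the alternating sums of $[\varphi]$ are integers of modulus less than 1. ∎

## 2. Box seminorms and dual functions

A *flow* is a measure preserving action $(T^v)_{v\in W}$ for which $v\mapsto T^vf$ is continuous in $L^2$. Functions other than eigenfunctions are taken to be real.

For a closed subgroup $V\subseteq W$, let $\mathcal I(V)$ be the $\sigma$-algebra of $V$-invariant sets. Choose a Følner sequence $(\Psi_M)$ in a finitely generated dense subgroup of $V$, and write $\operatorname{Av}_{v\in V}=\lim_M\operatorname{Av}_{v\in\Psi_M}$. By continuity, $\operatorname{Av}_{v\in V}T^vf=\mathbb E(f|\mathcal I(V))$ for every flow.

Following [HK] and [H], we attach to a list $\mathbf V=(V_1,\dots,V_s)$ of closed subgroups a measure $\mu_{\mathbf V}$ on $X^{\{0,1\}^s}$, invariant under the diagonal flow. We put $\mu_\emptyset=\mu$ and let $\mu_{\mathbf V,V}$ be the relatively independent square of $\mu_{\mathbf V}$ over $\mathcal I(V)$. For bounded $f$ and $s\ge1$, the *box seminorm* is given by
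$$\|f\|_{\mathbf V}^{2^s}=\int f^\otimes d\mu_{\mathbf V},\qquad f^\otimes(x)=\prod_\omega f(x_\omega).$$
Thus $\|f\|_V^2=\|\mathbb E(f|\mathcal I(V))\|_2^2=\operatorname{Av}_{v\in V}\int f\,T^vf\,d\mu$, and
$$\|f\|_{\mathbf V,V}^{2^{s+1}}=\|\mathbb E(f^\otimes|\mathcal I(V))\|^2_{L^2(\mu_{\mathbf V})}=\operatorname{Av}_{v\in V}\|f\cdot T^vf\|_{\mathbf V}^{2^s}.\tag{2.1}$$

It follows that the seminorm is $T$-invariant, does not decrease when the list is extended, and can be computed in any factor for which $f$ is measurable. By definition, $\|f^\otimes\|_{\mathbf V'}$ computed for $\mu_{\mathbf V}$ equals $\|f\|_{\mathbf V,\mathbf V'}^{2^s}$.

The seminorm does not depend on the order of the list. This is proved for actions of $\mathbb Z^r$ in [H] and [DKS, Section 2], and we apply it to the chosen dense subgroups. We write $\mathbf V^s$ for the list $\mathbf V$ repeated $s$ times.

**Lemma 2.1.** (i) *If $\mathcal I(V)\subseteq\mathcal I(V')$ on $X$, then $\|f\|_{V,\mathbf V}\le\|f\|_{V',\mathbf V}$.*

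(ii) *If $\Gamma$ is a lattice in a subspace $V$ and $\|f\|_{\mathbf V,V,V}=0$, then $\|f\|_{\mathbf V,\Gamma}=0$.*

**Proof.** Part (i) follows from (2.1) by induction. In (ii), put $F=f^\otimes\in L^2(\mu_{\mathbf V})$. Then $\operatorname{Av}_{v\in V}|\langle F,T^vF\rangle|^2\le\|F\|_{V,V}^4=0$, so $F$ is orthogonal to all eigenfunctions of $V$. Since $V/\Gamma$ is compact, $L^2(\mathcal I(\Gamma))$ is spanned by such eigenfunctions. ∎

Let $\mathcal D_{\mathbf V}$ be the set of *dual functions*
$$\mathbb E_{\mu_{\mathbf V}}\Big(\prod_{\omega\ne0}g_\omega(x_\omega)\,\Big|\,x_0\Big),\qquad |g_\omega|\le1.$$
This set is $T$-invariant. For $|f|\le1$, the choice $g_\omega=f$ gives a dual function $D_{\mathbf V}f$ with $\int f\,D_{\mathbf V}f\,d\mu=\|f\|_{\mathbf V}^{2^s}$.

By the mean ergodic theorem in $L^2(\mu_{\mathbf V})$, each $D\in\mathcal D_{\mathbf V,V}$ has the form
$$D=\operatorname{Av}_{v\in V}T^vg\cdot D_v.\tag{2.2}$$
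Here $g=g_{0\dots01}$, and $D_v\in\mathcal D_{\mathbf V}$ is formed from the functions $g_{\omega0}\,T^vg_{\omega1}$. The next lemma is a standard property of dual functions (cf. [TZ]).

**Lemma 2.2.** *If $D_1,\dots,D_m\in\mathcal D_{\mathbf V}$, then $|\int fD_1\cdots D_m\,d\mu|\le\|f\|_{\mathbf V}$.*

**Proof.** For a list of length 1 the product is invariant and bounded by 1, and the claim is clear. Assume it for a list $\mathbf V$ of length $s$, and let $D_j\in\mathcal D_{\mathbf V,V}$.

Expand each $D_j$ by (2.2), with averaging variable $v_j$. The limit is unchanged if all $v_j$ are shifted by the same $v\in\Psi_M$. Averaging over $v$ and using the induction hypothesis, we get
$$\Big|\int fD_1\cdots D_m\,d\mu\Big|^{2^s}\le\sup_{|G|\le1}\operatorname{Av}_{v\in\Psi_M}\|f\cdot T^vG\|_{\mathbf V}^{2^s}\le\big\|\operatorname{Av}_{v\in\Psi_M}T^{-v}f^\otimes\big\|_{L^2(\mu_{\mathbf V})}.$$
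Now let $M\to\infty$ and use (2.1). ∎

Let $\mathcal Z_{\mathbf V}$ be the invariant $\sigma$-algebra generated by $\mathcal D_{\mathbf V}$.

**Corollary 2.3.** *Let $|f|\le1$ and let $\mathbf V$ have length $s$.*

(i) *We have $\|f\|_{\mathbf V}^{2^s}\le\|\mathbb E(f|\mathcal Z_{\mathbf V})\|_2$, and $\|f\|_{\mathbf V}=0$ iff $\mathbb E(f|\mathcal Z_{\mathbf V})=0$. In particular, $\mathcal Z_{\mathbf V}$ increases with the list.*

(ii) *If $\|f\|_{\mathbf V}=0$, then $\|\mathbb E(f|\mathcal Y)\|_{\mathbf V}=0$ for every invariant $\sigma$-algebra $\mathcal Y$.*

**Proof.** For (i), pair $f$ with $D_{\mathbf V}f$ and use Lemma 2.2. For (ii), let $g=\mathbb E(f|\mathcal Y)$. By (2.2), $D_{\mathbf V}g$ is $\mathcal Y$-measurable. Hence $\int g\,D_{\mathbf V}g\,d\mu=\int f\,D_{\mathbf V}g\,d\mu=0$. ∎

The Host–Kra factor $\mathcal Z_s$ is $\mathcal Z_{\mathbf V}$ for the list consisting of $s+1$ copies of the whole acting group, $W$ or $\mathbb Z^r$. For an ergodic action, $\mathcal Z_1$ is the Kronecker factor $\mathcal K$, whose $L^2$ space is spanned by the eigenfunctions.

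## 3. Correlations along GP-mappings

In this section all functions are bounded by 1. The *correlation* of $f_0,\dots,f_k$ along a family $A=(a_0,\dots,a_k)$ of GP-mappings is
$$C(n)=\int\prod_{i=0}^kT^{a_i(n)}f_i\,d\mu .$$
It is unchanged if one mapping is subtracted from all the $a_i$. For $E\subseteq\mathbb Z^d$ we use the following terms.

- $C$ is *null on $E$* if $M^*(1_E|C|)=0$.
- A list $\mathbf U$ *controls* $(A,E)$, for a given flow, if $C$ is null on $E$ whenever $\|f_i\|_{\mathbf U}=0$ for some $i$.
- $A$ is *separated on $E$* if $a_i-a_j\to\infty$ on $E$ for all $i\ne j$.
- A nonempty list $\mathbf V$ of subspaces is *adapted* to $(A,E)$ if $A$ modulo $K$ is separated on $E$ for every subspace $K$ that contains no member of $\mathbf V$.

**Theorem 3.1.** *Let $k\ge1$ and let $\mathbf V$ be adapted to $(A,E)$. There is $s$, depending only on $A$, such that $\mathbf V^s$ controls $(A,E)$ for every flow.*

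We begin with three tools.

*Bounded perturbations.* Suppose that the correlation of $T^{v_0}f_0,\dots,T^{v_k}f_k$ along $A$ is null on $E$ for all $v_i\in W$. If the $b_i$ are bounded on $E$, then the correlation of $f_0,\dots,f_k$ along $(a_i+b_i)$ is null on $E$. This holds because the sets $\{T^{b_i(n)}f_i:n\in E\}$ are totally bounded in $L^2$.

*The van der Corput inequality.* Choose a member $o$ of $A$ and normalize it to be $0$. Put $E_h=E\cap(E+h)$ and $a^h(n)=a(n-h)$. Let $A_h$ consist of $a$ and $a^h$ for all members $a$ other than $o$. Let $C_h$ be the correlation along $A_h$ in which $a^h$ carries the same function $f_a$ as $a$. Then for every finite $H\subset\mathbb Z^d$,
$$M^*(1_E|C|)^2\le\operatorname{Av}_{h,h'\in H}M^*\big(1_{E_{h-h'}}|C_{h-h'}|\big).\tag{3.1}$$
Indeed, $1_E(n)|C(n)|=\langle f_o,u_n\rangle$ with $u_n=\pm1_E(n)\prod_{a\ne o}T^{a(n)}f_a$. In a Følner average one may replace $u_n$ by $\operatorname{Av}_{h\in H}u_{n-h}$, and (3.1) follows from the Cauchy–Schwarz inequality.

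*Arrangements.* An *arrangement* of $A$ on $E$ consists of a *base* $o\in A$ and a partition of the other members into nonempty *groups*. Each group has a *level* $t\geq1$, and we require
$$\deg_E(a-o)\le t,\qquad\deg_E(a-a')\le t-1$$
for all $a,a'$ in a group of level $t$. The *weight* is $(\dots,w_2,w_1)$, where $w_t$ counts the groups of level $t$. Weights are well ordered lexicographically, with higher levels compared first. An arrangement restricts to subsets of $E$, and to subfamilies containing $o$, with no increase in weight.

**Lemma 3.2.** *Let $A$ be arranged with base $o=0$, and let $o'$ belong to a group of the lowest level. Delete from $A_h$ the other members that differ from $o'$ by a constant on $E_h$. The remaining family has an arrangement on $E_h$ with base $o'$ and smaller weight, in which the members of the other groups keep their levels.*

**Proof.** Let $t$ be the lowest level. Replace each group $S$ not containing $o'$ by $\{a,a^h:a\in S\}$, with the same level. Members coming from the group of $o'$ differ from $o'$ by mappings of degree at most $t-1$ on $E_h$. If $t=1$ they have been deleted. Otherwise, make each of those remaining a separate group of level $t-1$. ∎

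**Proposition 3.3.** *For all $k,D\geq1$ there is $s_0$ with the following property. Let $A=(a_0,\dots,a_k)$ be separated on $E$, with $\deg_Ea_i\le D$ for all $i$. Suppose that one of the functions, $f_*$, satisfies $\|f_*\|_{\mathbf U}=0$ for every list $\mathbf U$ of $s_0$ one-dimensional subspaces. Then $C$ is null on $E$.*

**Proof.** Let $a_*$ be the member carrying $f_*$. Call an arrangement *admissible* if $a_*$ lies in a group of the highest level. One exists: take any base other than $a_*$ and make the remaining members singletons of level $D$.

We induct on the weight of an admissible arrangement, proving the statement with $s_0$ depending only on the weight and the number of members. Each step below at most doubles the number of members and does not raise the highest level. It can therefore lead to only finitely many weights and sizes, and we take the largest of the corresponding values of $s_0$.

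Let $t$ be the highest level and normalize $o=0$. By Lemma 1.4 we may split $E$ and assume that each member is almost linear or nonlinear on $E$. We may also assume that $E$ is not negligible.

*Case 1: all members are almost linear.* By the remark on bounded perturbations, we may replace them by linear mappings $L_0,\dots,L_k$, with $f_*=f_0$. These are distinct by separation. Choose $e\in\mathbb Z^d$ such that $u_j=(L_0-L_j)e\ne0$ for all $j\ge1$. For any one-dimensional subspace $U$ we have
$$M^*(|C|)\le\|f_0\|_{U,\mathbb Zu_1,\dots,\mathbb Zu_k}.$$
This is trivial for $k=0$. For the inductive step, use (3.1) with $o=L_k$ and $H=\{e,\dots,Me\}$. Then $C_{me}$ is a correlation along $L_0,\dots,L_{k-1}$ whose first function is $f_0\cdot T^{-mu_k}f_0$. Hölder's inequality and (2.1) give the bound as $M\to\infty$. By Lemma 2.1(ii), any $s_0\geq2k+1$ suffices in this case.

*Case 2: $t=1$ and some member $a$ is nonlinear.* Take the sets $B_h$ of (1.1) with $c=a$. Since $a-a^h$ is constant on $E_h$, the set $E_h\setminus B_h$ is negligible. Now (3.1), with $H$ a large cube, shows that $C$ is null.

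*Case 3: $t\ge2$ and $a_*-L$ is bounded on $E$ for a linear $L$.* Add $L-a_*$ to every member of the group of $a_*$. This bounded perturbation preserves separation. The modified group, the base, and all groups of level less than $t$ together form a set $S$ of mappings of degree at most $t-1$.

If $S$ is the whole family, keep the base and make the other members singletons of level $t-1$. Otherwise, choose a new base in one of the remaining groups of level $t$. Split the rest of that group into singletons of level $t-1$, and make $S$ a group of level $t$. In both cases the new arrangement is admissible and $w_t$ has decreased.

*Case 4: $t\ge2$ and $a_*$ is nonlinear.* Taking unions, choose sets $B_h$ that satisfy (1.1) for $a=a_*$ and all $c\in A$ at once. Fix $h$. By Lemma 1.3, split $E_h\setminus B_h$ into finitely many sets $E'$ on which each difference of members of $A_h$ is bounded or tends to infinity.

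Consider a non-negligible $E'$. Having bounded difference on $E'$ is an equivalence relation on $A_h$, and $a_*$ is alone in its class. Let $A'$ contain one member from each class. Then $A'$ is separated on $E'$ and has at least two members.

If $A$ has a group other than that of $a_*$, choose $o'$ in such a group of the lowest level and let it represent its class. Lemma 3.2 gives an admissible arrangement of $A'$ of smaller weight. If there is no other group, all differences in $A'$ have degree at most $t-1$. We then use singletons of level $t-1$ and any base other than $a_*$.

On $E'$, the correlation $C_h$ is a bounded perturbation of a correlation along $A'$ in which $a_*$ still carries $f_*$. By induction, $C_h$ is null on $E'$. Hence $M^*(1_{E_h}|C_h|)\le d^*(B_h)$, and (3.1), with $H$ a large cube, finishes the proof. ∎

We also need a familiar replacement device (cf. [F]).

**Lemma 3.4.** *Suppose that $C$ is not null on $E$, and fix $j$. There is a function $G$ with $|G|\le1$ such that the correlation remains non-null when $f_j$ is replaced by $G$. It also remains non-null when $f_j$ is replaced by $D_{\mathbf U}G$, for any list $\mathbf U$ with $\|G\|_{\mathbf U}>0$.*

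**Proof.** Take a Følner sequence along which the averages of $1_E|C|$ have a positive limit. Let $G$ be a weak limit point of the corresponding averages of
$$1_E(n)\operatorname{sign}C(n)\prod_{i\ne j}T^{a_i(n)-a_j(n)}f_i.$$
Then $\int f_jG\,d\mu>0$, so $G\ne0$. If $f_j$ is replaced by $g$, the new value of $M^*(1_E|C|)$ is at least $|\int gG\,d\mu|$. ∎

**Proof of Theorem 3.1.** By Lemma 1.5 we may assume that $\deg_Ea_i\le D$ for all $i$. We show by induction on $\dim W$ that $s$ can be chosen to depend only on $k$, $D$ and $\dim W$.

If $\mathbf V$ contains the zero subspace, then $\|f\|_{\mathbf V}\ge\|f\|_2$ and there is nothing to prove. This covers $\dim W=0$. So assume that it does not; then $A$ is separated on $E$. Let $s'$ be the value of $s$ for dimension $\dim W-1$.

*Claim. Let $\mathbf U$ be a nonempty list and $K$ a one-dimensional subspace. If $(\mathbf U,K)$ controls $(A,E)$ for some flow, then so does $(\mathbf U,\mathbf V^{s'})$.*

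Suppose not. After relabeling, $\|f_0\|_{\mathbf U,\mathbf V^{s'}}=0$ and $C$ is not null. Normalize $a_0=0$. Since $(\mathbf U,K)$ controls, Lemma 3.4 lets us replace $f_1,\dots,f_k$, one at a time, by members of $\mathcal D_{\mathbf U,K}$.

By (2.2), $f_j=\operatorname{Av}_{v\in K}T^vg_j\cdot D_{j,v}$ with $D_{j,v}\in\mathcal D_{\mathbf U}$. Let $l$ be the length of $\mathbf U$. Lemma 2.2, Hölder's inequality and the mean ergodic theorem give, for every $n$,
$$|C(n)|^{2^l}\le\lim_M\operatorname{Av}_{v_1,\dots,v_k\in\Psi_M}\Big\|f_0\prod_{j=1}^kT^{a_j(n)+v_j}g_j\Big\|_{\mathbf U}^{2^l}=\int F_0\prod_{j=1}^kT^{a_j(n)}F_j\,d\mu_{\mathbf U}.$$
Here $(\Psi_M)$ is the Følner sequence chosen for $K$, $F_j=\mathbb E(g_j^\otimes|\mathcal I(K))$ for $j\geq1$, and $F_0=\mathbb E(f_0^\otimes|\mathcal I(K))$.

The right side is a correlation along $A$ modulo $K$, for the flow of $W/K$ on the factor $\mathcal I(K)$ of $\mu_{\mathbf U}$. The image of $\mathbf V$ in $W/K$ is adapted to this family. Moreover $\|f_0^\otimes\|_{\mathbf V^{s'}}=0$, so $\|F_0\|_{\mathbf V^{s'}}=0$ by Corollary 2.3(ii). By induction the right side is null on $E$. Then so is $C$, a contradiction. The claim is proved.

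Now let $s=1+ks_0s'$, and suppose that $C$ is not null on $E$. By symmetry it suffices to show that $\|f_0\|_{\mathbf V^s}>0$. By Lemma 3.4 and Proposition 3.3, we may assume that $f_j\in\mathcal D_{\mathbf U_j}$ for $j=1,\dots,k$, where each $\mathbf U_j$ is a list of $s_0$ one-dimensional subspaces.

Put $\mathbf U=(\mathbf V,\mathbf U_1,\dots,\mathbf U_k)$. Then $f_1,\dots,f_k$ are $\mathcal Z_{\mathbf U}$-measurable, so replacing $f_0$ by $f_0'=\mathbb E(f_0|\mathcal Z_{\mathbf U})$ does not change $C$.

For the flow on the factor $\mathcal Z_{\mathbf U}$, the list $\mathbf U$ controls $(A,E)$ trivially, since only the zero function has zero seminorm there. Applying the claim $ks_0$ times to this flow, we find that $\mathbf V^s$ controls as well. Hence $\|f_0'\|_{\mathbf V^s}>0$, and $\|f_0\|_{\mathbf V^s}>0$ by Corollary 2.3(ii). ∎

**Corollary 3.5.** *Let $\mathbf V$ be adapted to $((0,a_1,\dots,a_k),E)$. There is $s$, depending only on the $a_i$, such that for every flow and every $E'\subseteq E$,*
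$$\operatorname{C-lim}1_{E'}(n)\prod_{i=1}^kT^{a_i(n)}f_i=0\quad\text{whenever }\|f_i\|_{\mathbf V^s}=0\text{ for some }i.$$

**Proof.** The squared norm of the average is at most the average of $1_{E\times E}|C|$ over $\Phi_N\times\Phi_N$. Here $C$ is the correlation along the $2k$ mappings $a_i(n)$, $a_i(m)$ of $(n,m)\in\mathbb Z^{2d}$. It suffices to check that $\mathbf V$ is adapted to this family on $E\times E$.

Let $K$ contain no member of $\mathbf V$, and work modulo $K$. Only the differences $a_i(n)-a_j(m)$ need attention. Since $a_i\to\infty$ on $E$, Lemma 1.3 shows that $\dot a_i(n)\ne0$ for $n\in E$ outside a negligible set. For such $n$ the polynomial $\dot a_i(n)(x)-\dot a_j(m)(y)$ is nonzero, and Lemma 1.3 in $\mathbb Z^{2d}$ applies. ∎

## 4. Joint ergodicity of several GP-sequences of transformations

To treat several ways of averaging at once, let $(m_N)$ be probability measures on a measurable space $\Omega$, and now put $\operatorname{C-lim}u=\lim_N\int u\,dm_N$. Ergodicity and joint ergodicity are understood accordingly.

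Let $T$ be a flow or an action of $\mathbb Z^r$, and let $\mathcal H_{\rm wm}$ be the orthogonal complement of its eigenfunctions. Let $(\Psi_M)$ be chosen for the whole acting group as in Section 2. By Wiener's lemma,
$$\operatorname{Av}_{v,v'\in\Psi_M}|\langle T^vf,T^{v'}f\rangle|\to0\qquad\text{for }f\in\mathcal H_{\rm wm}.\tag{4.1}$$
For generalized linear sequences, the following lemma appears in [BLS].

**Lemma 4.1.** *If $T^a$ is ergodic, then $\operatorname{C-lim}|\langle T^af,g\rangle|=0$ for all $f\in\mathcal H_{\rm wm}$ and $g\in L^2(X)$.*

**Proof.** We may assume that $f$ and $g$ are real and bounded. Then
$$|\langle T^af,g\rangle|^2\le\|\operatorname{Av}_{v\in\Psi_M}T^v(T^af\cdot g)\|_2^2=\operatorname{Av}_{v,v'\in\Psi_M}\int T^a(T^vf\,T^{v'}f)\cdot T^vg\,T^{v'}g\,d\mu .$$
The C-lim of the right side is $\operatorname{Av}_{v,v'\in\Psi_M}\langle T^vf,T^{v'}f\rangle\langle T^vg,T^{v'}g\rangle$. This tends to 0 by (4.1). ∎

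**Lemma 4.2.** *Let $T$ be a flow and let $T^a$ be ergodic. Suppose that $a$ is bounded modulo a subspace $V$ on a set $E$ with $\delta=\limsup m_N(E)>0$. Then $\|f\|_{W,W,\mathbf U}=0$ implies $\|f\|_{V,\mathbf U}=0$, for any list $\mathbf U$.*

**Proof.** Let $g\in\mathcal H_{\rm wm}$ be $V$-invariant. The values of $T^ag$ on $E$ form a totally bounded set. So there are $g_1,\dots,g_l$ with $\sum_j|\langle T^ag,g_j\rangle|\ge\|g\|_2^2/2$ on $E$, and Lemma 4.1 gives $g=0$. Hence $L^2(\mathcal I(V))$ is spanned by eigenfunctions. Their frequencies form a group $\Xi$ of linear functionals on $W$ vanishing on $V$.

For $\xi\in\Xi\setminus\{0\}$, ergodicity gives $\operatorname{C-lim}e^{2\pi ij\xi(a)}=0$ for all integers $j\ne0$. So $\xi(a)$ is uniformly distributed modulo 1. On $E$ we have $|\xi(a)|\le R|\xi|$, where $R$ bounds the distance from $a$ to $V$. Therefore $2R|\xi|\ge\delta$, and $\Xi$ is discrete.

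Consequently all members of $\Xi$ take integer values on some lattice $\Gamma$ of $W$. Then $\mathcal I(V)\subseteq\mathcal I(\Gamma)$, and Lemma 2.1 applies. ∎

The next lemma is a form of Furstenberg's unique lifting of invariant measures to isometric extensions (cf. [Fu]). We give a direct proof.

**Lemma 4.3.** *Let $\lambda$ be a self-joining of $m$ copies of an ergodic flow. If $\lambda$ is the product measure on $\mathcal K^{\otimes m}$, then it is the product measure on $\mathcal Z_s^{\otimes m}$ for every $s$.*

**Proof.** We enlarge one coordinate at a time, and identify that coordinate with $X$. It suffices to prove the following for $s\ge2$: if $\mathcal Z_{s-1}$ is independent under $\lambda$ of an invariant $\sigma$-algebra $\mathcal Y$ of $X^m$, then so is $\mathcal Z_s$.

Let $g$ be $\mathcal Y$-measurable with $|g|\le1$ and mean zero, and put $\psi=\mathbb E_\lambda(g|X)$. Then $\mathbb E(\psi|\mathcal Z_{s-1})=0$, so $\psi\in\mathcal H_{\rm wm}$. Let $\theta_v=\mathbb E(\psi\,T^v\psi|\mathcal Z_{s-1})$. By invariance of $\lambda$, $\|\theta_v\|_2^2=\int\psi\,\theta_v\,T^vg\,d\lambda$. Averaging over $v\in\Psi_M$ and using independence, we get
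$$\operatorname{Av}_v\|\theta_v\|_2^2\le\|\operatorname{Av}_v\theta_v\,T^vg\|_{L^2(\lambda)}=\|\operatorname{Av}_v\theta_v\otimes T^vg\|_{L^2(\mu\times\lambda)}\le\|\operatorname{Av}_vT^v\psi\otimes T^vg\|_{L^2(\mu\times\lambda)}.$$
The last inequality holds because $F\mapsto\mathbb E(\psi F|\mathcal Z_{s-1})$ is a contraction.

The right side tends to 0 by (4.1). By (2.1) and Corollary 2.3(i), $\mathbb E(\psi|\mathcal Z_s)=0$. Thus $g$ is orthogonal to $L^2(\mathcal Z_s)$. ∎

Call measurable mappings $a_1,\dots,a_k\colon\Omega\to W$ *regular* if, with $a_0=0$, the following two conditions hold.

**(R1)** $\operatorname{C-lim}e^{2\pi i\sum_j\xi_j(a_j)}$ exists for all linear functionals $\xi_1,\dots,\xi_k$.

**(R2)** There is a nonempty list $\mathbf V$ of subspaces such that, for every flow, $\operatorname{C-lim}\prod_iT^{a_i}f_i=0$ whenever some $\|f_i\|_{\mathbf V}=0$. Moreover, for each $V$ in $\mathbf V$, some $a_j-a_i$ with $0\leq i<j\le k$ is bounded modulo $V$ on a set $E$ with $\limsup m_N(E)>0$.

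**Theorem 4.4.** *Let $a_1,\dots,a_k$ be regular. Let $T$ be a flow, or, if the $a_i$ take values in $\mathbb Z^r\subset W=\mathbb R^r$, an action of $\mathbb Z^r$.*

(i) *If $T^{a_j-a_i}$ is ergodic for all $0\le i<j\le k$, then $\operatorname{C-lim}\prod_iT^{a_i}f_i=0$ whenever some $\mathbb E(f_i|\mathcal Z_s)=0$. Here $s+1$ is twice the length of $\mathbf V$.*

(ii) *$T^{a_1},\dots,T^{a_k}$ are jointly ergodic iff $T^{a_1}\times\dots\times T^{a_k}$ and all $T^{a_j-a_i}$, $1\le i\ne j\le k$, are ergodic. The "only if" part requires only* (R1).

**Proof.** *Necessity in* (ii). By (R1) and the spectral theorem, the single averages in question converge in norm. So it suffices to find their weak limits. The identity $\int T^{a_j-a_i}f\cdot g\,d\mu=\int T^{a_j}f\cdot T^{a_i}g\,d\mu$ settles the differences.

For the product, consider $f_1\otimes\dots\otimes f_k$, where each $f_i$ is an eigenfunction or lies in $\mathcal H_{\rm wm}$. If some $f_i\in\mathcal H_{\rm wm}$, the weak limit is zero by Lemma 4.1. If all the $f_i$ are eigenfunctions, they have constant modulus since $T$ is ergodic. In that case there is a scalar function $\chi$ on $\Omega$ with
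$$\prod_iT^{a_i}f_i=\chi\prod_if_i,\qquad\bigotimes_iT^{a_i}f_i=\chi\bigotimes_if_i.\tag{4.2}$$
Thus on eigenfunctions, joint ergodicity and ergodicity of the product say the same thing: $\operatorname{C-lim}\chi=0$ unless all the $f_i$ are constant.

*Part* (i) *for flows.* Apply Lemma 4.2 to each member of $\mathbf V$ in turn, and use (R2).

*Sufficiency in* (ii) *for flows.* Each $T^{a_i}$ is ergodic because the product is. By (i) we may assume that all the $f_i$ are $\mathcal Z_s$-measurable. Put $A_N(f)=\int\prod_iT^{a_i}f_i\,dm_N$, and define self-joinings $\lambda_N$ of $2k$ copies of $X$ by
$$\int f_1\otimes\dots\otimes f_k\otimes g_1\otimes\dots\otimes g_k\,d\lambda_N=\int A_N(f)A_N(g)\,d\mu .$$
They are invariant under the diagonal flow because $W$ is commutative.

The space of joinings is compact. By (4.2), every limit point of $(\lambda_N)$ is the product measure on $\mathcal K^{\otimes2k}$, and hence on $\mathcal Z_s^{\otimes2k}$ by Lemma 4.3. Taking $g_i=f_i$, and then $g_i=1$, gives $\|A_N(f)-\prod_i\int f_i\,d\mu\|_2\to0$.

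*Actions of $\mathbb Z^r$.* As in [Ko], we pass to the suspension flow on $X\times Q$, where $Q=[0,1)^r$:
$$\tilde T^v(x,t)=(T^{[t+v]}x,\{t+v\}).$$
On $\Omega\times Q^k$, with the measures $m_N\times\operatorname{Leb}$, put $\tilde a_i=a_i+u_i$, where $(u_1,\dots,u_k)\in Q^k$. These mappings are regular with the same $\mathbf V$, by dominated convergence in the $u_i$.

For $F\in L^2(X\times Q)$, the function $\int_Q\tilde T^uF\,du$ has integral $\int F$ over almost every fibre $X\times\{t\}$. Also, $\mathbb Z^r$ acts on each fibre by $T$. Therefore ergodicity of $T^{a_i}$, of $T^{a_j-a_i}$, or of the product implies the same property for $\tilde T$ and the $\tilde a_i$.

Put $\tilde f_i=f_i\otimes1_{[1/2,1)^r}$. For $t\in[0,1/2)^r$ and $u\in Q$, the condition $\{t+u\}\in[1/2,1)^r$ has probability $2^{-r}$ and forces $[t+u]=0$. Hence, for such $t$,
$$\int_{Q^k}\prod_i\tilde T^{a_i+u_i}\tilde f_i(x,t)\,du=2^{-rk}\prod_iT^{a_i}f_i(x).$$
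We have $\int\tilde f_i=2^{-r}\int f_i$. By (2.1) and Lemma 2.1(i), if $\mathbb E(f_i|\mathcal Z_s)=0$ for $T$, then $\mathbb E(\tilde f_i|\mathcal Z_s)=0$ for $\tilde T$. So both conclusions descend from $\tilde T$ to $T$. ∎

**Proof of Theorems 0.2 and 0.3.** Write $\mathcal T_i(n)=T^{a_i(n)}$, where $T$ is an action of $\mathbb Z^r$ and the $a_i$ are GP-mappings. We check that any GP-mappings are regular for averaging over $(\Phi_N)$.

For a generalized polynomial $\varphi$, the function $e^{2\pi i\varphi}$ is a uniform limit of linear combinations of indicators of GP-sets. This gives (R1), with limits independent of the Følner sequence.

For (R2), take a common refinement of the partitions given by Lemma 1.4 for the mappings $a_j-a_i$, $0\le i<j\le k$. For each cell $E$, the subspaces from Lemma 1.4(i) form a list $\mathbf V_E$ adapted to $((0,a_1,\dots,a_k),E)$. Let $\mathbf V$ be the concatenation of the lists $\mathbf V_E^s$ over the cells of positive density, with $s$ from Corollary 3.5. This list satisfies (R2).

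Theorems 0.2 and 0.3(i) now follow from Theorem 4.4. So do their versions for flows with real exponents.

For Theorem 0.3(ii), apply Corollary 3.5 to the suspension flow and the functions $f_i\otimes1$, with $W=\mathbb R$, $E=\mathbb Z^d$ and $\mathbf V=(\mathbb R)$. By Lemma 2.1(i), $\|f_i\otimes1\|_{\mathbb R,\dots,\mathbb R}\le\|f_i\|_{\mathbb Z,\dots,\mathbb Z}$. ∎

**Remark.** The limits in (R1) do not depend on the Følner sequence. By the spectral theorem and Theorem 0.2, neither does the joint ergodicity of GP-sequences.

**Proof of Corollary 0.4.** The Host–Kra factors of a weakly mixing transformation are trivial [HK], so the "if" part follows from Theorem 0.3(ii). Conversely, by Theorem 0.2, $T^\varphi$ is ergodic for $\varphi=\varphi_i$ and for $\varphi=\varphi_i-\varphi_j$. Lemma 4.1, with $f\ne0$ of mean zero and $g=T^cf$, shows that $\{\varphi=c\}$ has density zero. ∎

**Proof of Corollary 0.5.** Let $S$ be ergodic and let a real function $f$ have continuous spectral measure. This measure is also the spectral measure of a function in a weakly mixing Gaussian system. The norms of single averages depend only on the spectral measure, so Corollary 0.4 gives $\operatorname{C-lim}S^{\varphi(n)}f=0$. Thus $S^{\varphi(n)}$ is ergodic iff $\operatorname{C-lim}\lambda^{\varphi(n)}=0$ for all eigenvalues $\lambda\ne1$ of $S$.

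Apply this to $T_1\times\dots\times T_k$ and to $T_i^{-1}T_j$, which are ergodic by Theorem 0.1. The eigenspaces of $T_i^{-1}T_j$ are one-dimensional and invariant under $T_i$ and $T_j$. Hence its eigenvalues are eigenvalues of the product, and Theorem 0.2 finishes the proof. ∎

## 5. Joint ergodicity of GP-sequences along primes

We follow the comparison method of [FHK], in the form used in [BLS]. For a real function $w$ on $\mathbb Z$ supported in $[1,N]$, put
$$\Delta_hw(n)=\prod_{\omega\in\{0,1\}^s}w(n+\omega\cdot h),\qquad\|w\|_{U^s}^{2^s}=N^{-s-1}\sum_{n\in\mathbb Z,\,h\in\mathbb Z^s}\Delta_hw(n).$$
Up to constants these are the Gowers norms, and $\|w\|_{U^s}\le c_s\|w\|_{U^{s+1}}$. Sequences inside these norms are always restricted to $[1,N]$.

**Lemma 5.1.** *Let $\deg_Ea_i\le D$ for $i=1,\dots,k$, let $|f_i|\le1$, and let $w$ be supported in $E\cap[1,N]$. Then*
$$\Big\|\frac1N\sum_nw(n)\prod_{i=1}^kT^{a_i(n)}f_i\Big\|_2\le c\|w\|_{U^s},$$
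*where $c$ and $s$ depend only on $k$ and $D$.*

**Proof.** Induct on the weight of an arrangement of $(0,a_1,\dots,a_k)$ with base 0. For $k=0$ the left side is $\|w\|_{U^1}$. In general its square equals
$$\frac1N\sum_{|h|<N}\frac1N\sum_nw(n)w(n-h)C_h(n).$$
Choose $o'$ as in Lemma 3.2, and absorb the functions of the deleted members into the function carried by $o'$. Subtract $o'$ from all members. By the Cauchy–Schwarz inequality and the induction hypothesis, the inner average is at most $c\|w\cdot w(\cdot-h)\|_{U^s}$. By Hölder's inequality, the whole expression is at most $c'\|w\|_{U^{s+1}}^2$. The constants are uniform for the same reason as in Proposition 3.3. ∎

Let $q$ run through the products of initial segments of the primes, and let $R(q)=\{1\le b\le q:\gcd(b,q)=1\}$. Let $\Lambda'(n)=\log n$ for prime $n$, and $\Lambda'(n)=0$ otherwise. Put
$$w_{q,b}(n)=\frac{|R(q)|}q\Lambda'(qn+b)-1 .$$
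We use two known results.

**(P1)** ([GT1], [GT2], [GTZ]; see [FHK] for this form.) For every $s$,
$$\lim_{q\to\infty}\limsup_{N\to\infty}\max_{b\in R(q)}\|w_{q,b}\|_{U^s}=0 .$$

**(P2)** (A consequence of [GT1], Proposition 11.2.) Given a nilmanifold $Z$, a continuous function $F$ on it and $\varepsilon>0$, there are $t$ and $M$ such that, for all $N$, all $w$, all translations $g$ and all $z\in Z$,
$$\Big|\frac1N\sum_{n=1}^Nw(n)F(g^nz)\Big|\le M\|w\|_{U^t}+\frac\varepsilon N\sum_{n=1}^N|w(n)| .$$
In [GT1] the group is connected and $F$ is Lipschitz. The general case follows by the usual embedding of $Z$ into a nilmanifold of a connected group, and uniform approximation.

**Lemma 5.2.** *For a GP-set $E\subseteq\mathbb Z$, statement* (P1) *also holds for the sequences $w_{q,b}(n)1_E(qn+b)$.*

**Proof.** Write $w=w_{q,b}$. First let $\eta(n)=F(g^{qn+b}z)$, with $F$ continuous on a nilmanifold $Z$. Each $\Delta_h\eta$ is the fixed function $F^{\otimes2^s}$ evaluated along an orbit in $Z^{2^s}$. Since $|w|\le w+2$, (P2) and Hölder's inequality give
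$$\|w\eta\|_{U^s}^{2^s}\le cM\|w\|_{U^{s+t}}^{2^s}+\varepsilon\|w+2\|_{U^s}^{2^s}.$$
So (P1) holds for $w\eta$.

Now represent $1_E$ by Theorem 1.1, and fix $\varepsilon>0$. A piecewise polynomial function is continuous almost everywhere. Hence there are continuous $0\le F_1\le F_2\le1$ with $F_1(g^nz)\le1_E(n)\le F_2(g^nz)$, such that $F_2-F_1$ has mean at most $\varepsilon$ on each component of $Z$.

Let $\eta_1,\eta_2$ be the corresponding sequences, and put $\eta=\eta_2-\eta_1$. The points $g^{qn+b}z$ are uniformly distributed in a union of components. So $\limsup_N\|\eta\|_{U^s}^{2^s}\le c\varepsilon$ for all $q$ and $b$. Finally,
$$\|w\,1_E(q\cdot+b)\|_{U^s}\le\|w\eta_1\|_{U^s}+\|(w+2)\eta\|_{U^s}\le\|w\eta_1\|_{U^s}+\|w\eta\|_{U^s}+2\|\eta\|_{U^s},$$
and $\varepsilon$ is arbitrary. ∎

**Proposition 5.3.** *Let $T$ be a flow, $a_i\colon\mathbb Z\to W$ GP-mappings, $E$ a GP-set, and $u(n)=1_E(n)\prod_iT^{a_i(n)}f_i$ with bounded $f_i$. Then, with $p$ running through the primes,*
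$$\lim_{q\to\infty}\limsup_{N\to\infty}\big\|\operatorname{Av}_{p\le N}u(p)-\operatorname{Av}_{b\in R(q)}\operatorname{Av}_{1\le n\le N/q}u(qn+b)\big\|_2=0 .$$

**Proof.** By Lemma 1.5 we may assume that $\deg_Ea_i\le D$. Then $a_i(qn+b)$ has degree at most $D$ on $\{n:qn+b\in E\}$. By the prime number theorem,
$$\operatorname{Av}_{p\le N}u(p)=\operatorname{Av}_{1\le n\le N}\Lambda'(n)u(n)+o(1).$$
Splitting into residue classes, we see that the difference in the statement equals
$$\operatorname{Av}_{b\in R(q)}\operatorname{Av}_{1\le n\le N/q}w_{q,b}(n)u(qn+b)+o(1).$$
Now apply Lemmas 5.1 and 5.2. ∎

**Proof of Theorem 0.6.** By Theorem 4.4, it suffices to show that GP-mappings are regular for averaging over primes.

For (R1), apply Proposition 5.3 to a rotation flow on the circle. The averages along each progression converge, so the averages along primes form a Cauchy sequence.

For (R2), take the cells $E$ and the lists $\mathbf V_E^s$ from the proof of Theorem 0.2. Keep only the cells of positive upper relative density in the primes, since the others contribute nothing. Suppose that some $\|f_i\|_{\mathbf V_E^s}=0$. Corollary 3.5, with $E'=E\cap(q\mathbb Z+b)$, shows that the averages of $u(qn+b)$ tend to 0 for all $q$ and $b$. By Proposition 5.3, so do the averages of $u(p)$. ∎

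## 6. GP-families of a continuous parameter

Generalized polynomials of a real variable are defined in the same way as above. In this section, ergodicity and joint ergodicity refer to the averages $\frac1b\int_0^b\dots\,dt$ as $b\to\infty$.

**Theorem 6.1.** *Let $T$ be a flow and let $a_1,\dots,a_k\colon\mathbb R\to W$ be GP-mappings. The families $T^{a_1(t)},\dots,T^{a_k(t)}$ are jointly ergodic iff $T^{a_1(t)}\times\dots\times T^{a_k(t)}$ and all $T^{a_j(t)-a_i(t)}$, $i\ne j$, are ergodic.*

As in [BLS], we reduce to the discrete case by means of the following result.

**Theorem 6.2** ([BLM]). *Let $\tau$ be a bounded measurable mapping from $[0,\infty)$ to a separable Banach space. If $L_\theta=\lim_N\frac1N\sum_{n=1}^N\tau(n\theta)$ exists for almost every $\theta>0$, then $L=\lim_b\frac1b\int_0^b\tau(t)\,dt$ exists, and $L_\theta=L$ for almost every $\theta>0$.*

**Proof of Theorem 6.1.** For each $\theta$, the mappings $n\mapsto a_i(n\theta)$ are GP-mappings on $\mathbb Z$, so they satisfy (R1). By Theorem 6.2, (R1) holds for the continuous averages too. Necessity now follows from Theorem 4.4(ii).

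Conversely, assume that the product and the differences are ergodic. Apply Theorem 6.2 to their single averages, for a countable dense set of functions. For almost every $\theta$, the sequences $T^{a_i(n\theta)}$ then have ergodic product and ergodic differences. By the flow version of Theorem 0.2, these sequences are jointly ergodic. Applying Theorem 6.2 to $\tau(t)=\prod_iT^{a_i(t)}f_i$ completes the proof. ∎
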